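\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\sK}{\mathsf K}
\newcommand{\sB}{\mathsf B}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\cro}{\mathrm{cr}}

\title{The KPZ equation and the cutoff profile of the weakly biased card shuffle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
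The biased card shuffle is a random walk on the symmetric group which interpolates between the oriented swap process ($q=0$) and the adjacent transposition shuffle ($q=1$). For fixed $q<1$ its total variation cutoff profile is the GOE Tracy--Widom distribution. We find the cutoff window and profile when $1-q$ is of order $N^{-1/3}$, where $N$ is the number of cards. The window carries a $\log\log N$ shift. The profile is the distance between white noise and white noise plus a multiple of the exponentiated narrow wedge solution of the KPZ equation. These profiles form a one-parameter family joining the Gaussian profile to the GOE one. The main tool is an exact expansion of the density of the shuffle with soft boundaries, obtained by Fourier analysis of random matrices over a finite field.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{biased card shuffle} with parameter $q\in[0,1]$ is a continuous-time Markov chain on the symmetric group $\mathfrak S_N$. We write $\sigma(x)$ for the card in position $x$. Two neighboring cards are exchanged at rate $1$ if they are in increasing order, and at rate $q$ otherwise. The chain is also known as the colored asymmetric simple exclusion process (ASEP) on a segment. For $q>0$ it is reversible for the \emph{Mallows measure} $\pi_N(\sigma)\propto q^{-\mathrm{inv}(\sigma)}$. We are interested in
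$$
d_N(t)=\max_{\sigma}\bigl\|\P(\sigma_t\in\cdot\mid\sigma_0=\sigma)-\pi_N\bigr\|_{\TV}.
$$

At $q=0$ the chain is the oriented swap process of Angel, Holroyd and Romik \cite{AHR}, and $d_N(t)$ is the probability that it has not been absorbed by time $t$. Bufetov, Gorin and Romik \cite{BGR} found the limit law of the absorbing time. For fixed $q\in(0,1)$, linear mixing was proved in \cite{BBHM} and cutoff in \cite{LL1}. The profile was conjectured by Bufetov and Nejjar \cite{BN} and established by Zhang \cite{Zh}.

\begin{theorem}[\cite{BGR,Zh}]\label{thm:GOE}
Fix $q\in[0,1)$, and let $F_1$ be the GOE Tracy--Widom distribution function. For every real $u$,
$$
\lim_{N\to\infty}d_N\Bigl(\frac{2N+2^{1/3}N^{1/3}u}{1-q}\Bigr)=1-F_1(u).
$$
\end{theorem}

The symmetric chain behaves differently. At $q=1$ cutoff occurs at time $N^2\log N/(2\pi^2)$ \cite{La1}, and the profile of the symmetric exclusion process on a circle is Gaussian \cite{La2}. Labb\'e and Lacoin \cite{LL2} studied how the leading order of the mixing time of the exclusion process changes as the bias vanishes, and found a transition at bias $(\log N)/N$. Their results do not describe the cutoff window. This leaves the question of where Theorem \ref{thm:GOE} stops being true, and what replaces it.

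We show that the profile changes at the much larger bias $N^{-1/3}$. Let $\cZ(T,X)$ solve the stochastic heat equation
$$
\partial_T\cZ=\tfrac12\partial_X^2\cZ+\cZ\dot W,\qquad \cZ(0,\cdot)=\delta_0,
$$
with space-time white noise $\dot W$. Thus $\log\cZ$ is the narrow wedge solution of the KPZ equation. Let $B$ be an independent two-sided Brownian motion, and put $\kappa=e^{T/24-s}$. Define $\cD_T(s)$ to be the total variation distance between the laws of the two processes
$$
X\mapsto B(X)\qquad\text{and}\qquad X\mapsto B(X)+\kappa\int_0^X\cZ(T,y)\,dy .
$$
By the Cameron--Martin formula,
\begin{equation}\label{eq:L}
\cD_T(s)=\E(1-\cL)_+,\qquad
\cL=\E\Bigl[\exp\Bigl(\kappa\!\int\!\cZ(T,X)\,dB(X)-\frac{\kappa^2}2\!\int\!\cZ(T,X)^2dX\Bigr)\Bigm|B\Bigr].
\end{equation}
Our main result is the following.

\begin{theorem}\label{thm:main}
Suppose that $q=q_N$ satisfies $N(1-q)^3\to4T\in(0,\infty)$. For real $s$, set
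\begin{equation}\label{eq:t}
t=\frac{2N}{1-q}+\frac{2}{(1-q)^2}\bigl(\log\log N-\log6+2s\bigr).
\end{equation}
Then $d_N(t)\to\cD_T(s)$ as $N\to\infty$.
\end{theorem}

The function $\cD_T$ takes values in $(0,1)$, with limits $1$ at $-\infty$ and $0$ at $+\infty$. So the cutoff window has order exactly $N^{2/3}$, and it lies $\log\log N$ window lengths after the time $2N/(1-q)$. The new profiles connect the two classical ones.

\begin{theorem}\label{thm:limits}
For all real $s$ and $u$,
$$
\lim_{T\to0}\cD_T\bigl(s-\tfrac14\log(4\pi T)\bigr)=\operatorname{erf}\bigl(e^{-s}/\sqrt8\bigr),\qquad
\lim_{T\to\infty}\cD_T\bigl(\tfrac12T^{1/3}u\bigr)=1-F_1(u).
$$
\end{theorem}

Substituting $s=\frac12T^{1/3}u$ in \eqref{eq:t} gives back the time scale $2^{1/3}N^{1/3}u/(1-q)$ of Theorem \ref{thm:GOE}.

The proof follows the outline of \cite{BGR}: pass from the segment to $\Z$, and then use the shift-invariance of \cite{BGW} to reduce to a single species. At $q=0$ the first step is done by the deterministic cut-off and push-back operators of \cite{AHR}. For fixed $q>0$, the papers \cite{BN,Zh} use multiplication by Mallows elements of the Hecke algebra, with errors that are negligible on the scale $N^{1/3}$. We borrow that idea. In our window, however, the last trace of the initial condition is as small as the equilibrium fluctuations, so we need the density of the law itself.

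Section \ref{sec:ff} computes this density exactly for a shuffle with soft boundaries, as a sum over rook placements. Section \ref{sec:asep} identifies the coefficients of the sum with $\cZ$. Section \ref{sec:shuffle} removes the soft boundaries and shows that the sum converges to $\cL$. The factor $\log N$ in \eqref{eq:t} appears because displacements of the cards on each of about $\log N$ scales carry the same amount of information.

\subsection*{Notation}
We set $q=e^{-b}$, $\gamma=(1-\sqrt q)^2$ and $L=4/b^2$. For an arrangement $w$ of cards, the \emph{height function} is
$$
h_w(a,x)=\#\{y\ge x: w(y)\le a\}.
$$
A pair $(a,x)$ is called a \emph{cell}. It is a \emph{dot} of $w$ if $w(x)=a$. For a cell we always write $R=N+1-x$ and $d=a-R$. The reverse permutation has height function $\min(a,R)$, and its dots lie on the antidiagonal $d=0$. In Sections \ref{sec:asep} and \ref{sec:shuffle} the constants $c,C$ may depend on $T$ and $s$.

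\section{Random matrices over a finite field}\label{sec:ff}

In this section $q\in(0,1)$ is arbitrary. On the permutations of a finite interval, let $T_i$ be the Markov kernel which exchanges the cards in positions $i,i+1$ with probability $1$ if they are in increasing order, and with probability $q$ otherwise. The shuffle has generator $\sum_i(T_i-1)$. Let $T_i^*$ be the kernel which does the same to the inverse permutation. These are the left and right multiplications by the generators of the Hecke algebra \cite{DR,Buf}. Hence every $T_i$ commutes with every $T_j^*$, and all of them preserve the Mallows measure.

Any permutation is obtained from the identity by applying the $T_i^*$ along a reduced word. A Markov kernel cannot increase total variation distance, so the maximum in the definition of $d_N(t)$ is attained at the identity.

Let $P\ge1$, $I=\{1-P,\dots,N+P\}$ and $M=N+2P$. Let $\Omega$ be the set of arrangements on $I$ of the cards $1,\dots,N$, of $P$ identical \emph{low} cards of value $0$, and of $P$ identical \emph{high} cards of value $N+1$. A permutation of $I$ projects to $\Omega$ by merging its cards $\le0$ and merging its cards $>N$. Write $\pi$ for the image of the Mallows measure. For $\sigma\in\Omega$ and $0\le a\le N$ put $\hat h_\sigma=h_\sigma-P$, so that $\hat h_\sigma\le\min(a,R)$.

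Define a Markov kernel $\sK$ from permutations of $I$ to $\Omega$ as follows.
\begin{enumerate}
\item Apply the $T_i^*$ along a reduced word which exchanges the block of the $P$ lowest values with the block of the next $N$.
\item Resample the relative order of the $2P$ highest cards from the Mallows measure.
\item Apply the $T_i^*$ along a reduced word which exchanges the block of the $N$ lowest values with the block of the next $P$. Then project to $\Omega$.
\end{enumerate}
Step (2) is the long-time limit of a semigroup generated by some of the $T_i^*-1$. Thus $\sK$ commutes with the dynamics. If $w_t^I$ is the shuffle on $I$ started from the identity, then
\begin{equation}\label{eq:mu}
\mu_t=\E\,\sK(w^I_t,\cdot)
\end{equation}
is the law of the shuffle on $\Omega$ started from $\nu=\sK(\mathrm{id},\cdot)$.

For a cell $(a,x)\in[1,N]\times I$ and a permutation $w$ of $I$, set
\begin{gather*}
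\chi_w(a,x)=\1\{w(x)>a,\ w^{-1}(a)<x\}-\frac{\1\{w(x)=a\}}{1-q},\\
\psi_w(a,x)=\sqrt{q(1-q)}\;q^{\,h_w(a,x)-(a+R)/2}\,\chi_w(a,x).
\end{gather*}
For $\sigma\in\Omega$ define $\chi_\sigma$ and $\psi_\sigma$ in the same way, with $\hat h_\sigma$ in place of $h_w$. A \emph{rook placement} is a set $Y$ of cells with distinct $a$'s and distinct $x$'s. Let $\cro(Y)$ be the number of pairs of its cells with $a<a'$ and $x<x'$. For a function $u$ on cells, write $u^Y$ for the product of its values over $Y$, and define
$$
\cE(u)(\sigma)=\sum_Yq^{\cro(Y)}\,u^Y\psi_\sigma^Y .
$$

\begin{theorem}\label{thm:density}
Put $c_0=\prod_{i=P+1}^M(1-q^i)$ and $c_1=\prod_{i=P+1}^{2P}(1-q^i)$. For all $w$ and $\sigma$,
\begin{equation}\label{eq:density}
\frac{\sK(w,\sigma)}{\pi(\sigma)}=\frac{c_0}{c_1}\,\cE(\psi_w)(\sigma).
\end{equation}
Moreover, for any real numbers $r_Y$,
\begin{equation}\label{eq:bessel}
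\Bigl\|\sum_Yr_Y\,q^{\cro(Y)}\psi_\sigma^Y\Bigr\|^2_{L^2(\pi)}\le c_0^{-1}\sum_Yr_Y^2 .
\end{equation}
\end{theorem}

\begin{proof}
We first let $q=1/p$ with $p$ prime and work over $\mathbb F_p$. Rows of matrices are indexed by positions and columns by cards. We use three standard facts \cite{Iw,So}. Here $\sB$ denotes the group of invertible upper triangular matrices of the appropriate size.
\begin{itemize}
\item Every double coset $\sB X\sB$ of rectangular matrices contains a unique partial permutation matrix $\tau$, called the \emph{type} of $X$. The number $h_\tau(a,x)$ of ones in rows $\ge x$ and columns $\le a$ is the rank of the corresponding submatrix of $X$.
\item The coset has $(p-1)^kp^n$ elements. Here $k$ is the number of ones of $\tau$, and $n$ is the number of entries lying above a one in its column or to the right of a one in its row.
\item For invertible matrices, right multiplication by a uniform element of $\sB s_i\sB$ changes the type according to $T_i^*$. The type of a uniform invertible matrix has the Mallows law.
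\end{itemize}

\emph{A matrix model for $\sK$.} Let $g$ be uniform in $\sB w\sB$. Let $G_1$ consist of its columns $1,\dots,N$, let $U_a$ be the span of the first $a$ of them, and put $U=U_N$. Consider the effect of $\sK$ on the flag spanned by the columns of $g$. Step (1) produces a flag beginning with $U_1\subset\dots\subset U_N$. Step (2) completes these spaces to a uniformly random full flag. Step (3) chooses a uniform complement $V$ of $U$ inside the member of dimension $N+P$. So $V$ is uniform among the $P$-dimensional spaces with $V\cap U=0$. For the resulting $\sigma$, the height $h_\sigma(a,x)$ is the dimension of the projection of $V+U_a$ to the rows $\ge x$.

Let $G_0$ and $C$ be independent uniform matrices of sizes $M\times P$ and $P\times N$, and put
$$
G=[\,G_0\mid G_1+G_0C\,].
$$
This matrix has full column rank with probability $c_1$. Conditionally on that event, its type, with the first $P$ columns merged, has law $\sK(w,\cdot)$. A uniform $M\times(P+N)$ matrix has full rank with probability $c_0$, and then its merged type has law $\pi$. It therefore suffices to show that the density of $G$ with respect to the uniform measure equals $\cE(\psi_w)(\sigma)$ at matrices of merged type $\sigma$.

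\emph{Fourier inversion.} Fix a nontrivial additive character $e$ of $\mathbb F_p$. Averaging over $C$ shows that the density at $X=[X_0\mid X_1]$ is
\begin{equation}\label{eq:fourier}
\sum_{\Xi}\E\,e(\operatorname{tr}\Xi^{\top}G_1)\cdot\1\{\Xi^\top X_0=0\}\,e(-\operatorname{tr}\Xi^\top X_1),
\end{equation}
where $\Xi$ runs over $M\times N$ matrices. The expectation is constant on the double cosets of the \emph{lower} triangular groups. These cosets $O_Y$ are indexed by rook placements, and
$$
|O_Y|=q^{\cro(Y)}\prod_{(a,x)\in Y}(p-1)\,p^{N+P-x+a-1}.
$$

Let $\tau$ be a partial permutation matrix. Let $u$ be a uniform row vector supported on indices $\ge x$ with $u_x\ne0$. Let $v$ be an independent uniform column vector supported on indices $\le a$ with $v_a\neq0$. Then $\E\,e(u\tau v)$ is a product over the ones of $\tau$ in rows $\ge x$ and columns $\le a$. A one at the corner cell $(a,x)$ contributes $-q/(1-q)$. Any other one in row $x$ or column $a$ contributes $0$. Each remaining one contributes $q$. Hence
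\begin{equation}\label{eq:one}
\E\,e(u\tau v)=q^{h_\tau(a,x)}\chi_\tau(a,x),
\end{equation}
where $\chi_\tau$ is $-1/(1-q)$ in the first case, $0$ in the second, and $1$ if neither occurs. This agrees with the earlier definition of $\chi$.

The rows of a uniform element of $\sB$ are independent, and so are its columns. Write $g=b_1wb_2$ and take for $\Xi$ the matrix of $Y$. Then \eqref{eq:one} gives
$$
\E\,e(\operatorname{tr}\Xi^\top G_1)=(q^{h_w}\chi_w)^Y.
$$
Next, let $\Psi_Y(X)$ be the sum over $\Xi\in O_Y$ of the last two factors in \eqref{eq:fourier}. It depends only on the type $\tau$ of $X$, so take $X=\tau$. A uniform element of $O_Y$ has the form $\sum_iu_i^\top v_i^\top$. Here the pairs $(u_i,v_i)$ are independent and are as above, one for each cell of $Y$, except that $v_i$ is supported in $[1,N]$. The condition $\Xi^\top X_0=0$ means that $u_iX_0=0$ for every $i$. Its indicator is obtained by giving each $v_i$ another $P$ uniform coordinates and averaging the character over them. So \eqref{eq:one} applies again, and
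\begin{equation}\label{eq:Psi}
\Psi_Y(X)=|O_Y|\,(q^{h_\tau}\chi_\tau)^Y.
\end{equation}
Since $h_\sigma=\hat h_\sigma+P$ and $(p-1)p^{N-x+a-1}=q(1-q)q^{-(a+R)}$, the sum \eqref{eq:fourier} equals $\cE(\psi_w)(\sigma)$.

\emph{General $q$.} Both sides of \eqref{eq:density} are rational in $q$ and agree at infinitely many points, so they agree for all $q$. For uniform $X$, orthogonality of characters gives
$$
\sum_\tau\P(X\text{ has type }\tau)\,\Psi_Y(\tau)\Psi_{Y'}(\tau)=\1\{Y=Y'\}\,|O_Y|\,q^{P|Y|}.
$$
By \eqref{eq:Psi} this too is an identity of rational functions. Each weight $\P(X\text{ has type }\tau)$ is a product of powers of $q$ and $1-q$, and is positive for every $q\in(0,1)$. Apply the identity to the square of a linear combination of the $\Psi_Y$, and discard the types that do not have full rank. After normalization this bounds the left side of \eqref{eq:bessel} by $c_0^{-1}\sum_Y r_Y^2q^{\cro(Y)}$.
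\end{proof}

We will use \eqref{eq:bessel} as follows. Let $u,v$ be random functions on cells. Let $F\in[0,1]$ be a random variable which vanishes unless the Euclidean norms $\|u\|,\|v\|$ are below a given constant. Let $(u',v',F')$ be an independent copy of $(u,v,F)$. Enlarging the sum over rook placements to a sum over all tuples of cells gives
\begin{align}
\bigl\|\E\bigl[F(\cE(u)-\cE(v))\bigr]\bigr\|^2_{L^2(\pi)}
&\le c_0^{-1}\sum_{k\ge0}\frac1{k!}\bigl\|\E\bigl[F(u^{\otimes k}-v^{\otimes k})\bigr]\bigr\|^2\nonumber\\
&=c_0^{-1}\,\E\bigl[FF'\bigl(e^{\langle u,u'\rangle}-2e^{\langle u,v'\rangle}+e^{\langle v,v'\rangle}\bigr)\bigr].\label{eq:fock}
\end{align}
In the same way, $\|\cE(u)\|_{L^2(\pi)}^2\le c_0^{-1}e^{\|u\|^2}$ for deterministic $u$.

We also need to know that $\nu$ is close to the arrangement $\sigma^\circ$ which has the high cards on the left, then $1,\dots,N$ in order, then the low cards. Its height function is $\hat h^\circ=\min(R,\rho_a)$, where $\rho_a=\min(a,(a+1-x)_+)$.

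\begin{lemma}\label{lem:nu}
Under $\nu$ we have $\hat h_\sigma\le\hat h^\circ$ almost surely, and $\E q^{\hat h_\sigma(a,x)}-q^{\hat h^\circ(a,x)}\le q^{3R/4}$.
\end{lemma}

\begin{proof}
Use the matrix model with $w=\mathrm{id}$. The projection of $U_a$ to the rows $\ge x$ has dimension $\rho_a$. This gives the first claim for $q=1/p$. It follows for all $q$, because $\nu(\sigma)$ is rational in $q$.

The quantity $q^{h_\sigma(a,x)}$ is the probability that a uniform linear form $y$ in the rows $\ge x$ vanishes on $V+U_a$. If $y$ does not vanish on $U$, it vanishes on $V$ with probability $q^P$. If $y\ne0$ vanishes on $U$, this probability is $(p^P-1)/(p^{2P}-1)$. Thus
$$
\E q^{\hat h_\sigma(a,x)}=q^R+(q^{\rho_a}-q^{\rho_N})+\frac{q^{\rho_N}-q^{R+P}}{1+q^P}.
$$
This identity extends to all $q$, and its right side is at most $q^R+q^{\rho_a}$. Subtracting $q^{\hat h^\circ}=\max(q^R,q^{\rho_a})$ leaves at most $\min(q^R,1)\le q^{3R/4}$.
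\end{proof}

\section{The colored ASEP on $\Z$}\label{sec:asep}

From now on $q$ and $t$ are as in Theorem \ref{thm:main}. Since $2N\gamma/(1-q)=2N\tanh(b/4)$, we have
\begin{equation}\label{eq:m}
m:=b\,e^{bN/2-\gamma t}=(1+o(1))\,\kappa\,b\sqrt{6/\log N},\qquad bt\sim 2N,\qquad 2t/L^2\to T.
\end{equation}
Let $w_t$ be the shuffle on $\Z$ started from the identity. Define
$$
z_t(a,x)=b^{-1}e^{\gamma t}q^{\,h_{w_t}(a,x)+(x-a-1)/2},\qquad z_t(x)=z_t(0,x),
$$
so that $\psi_{w_t}=\sqrt{q(1-q)}\,m\,z_t\,\chi_{w_t}$. The variables $\eta(x)=\1\{w_t(x)\le0\}$ form the ordinary ASEP with step initial condition, and $z_t(x)$ is its Hopf--Cole transform. We rely on the following known results.

\begin{proposition}\label{prop:known}
\begin{enumerate}
\item[(a)] The law of $w_t$ is invariant under inversion \cite{BB} and under conjugation by translations. If $a_1\le\dots\le a_n$ and $x_1\ge\dots\ge x_n$, then $(z_t(a_i,x_i))_i$ has the same law as $(z_t(x_i-a_i))_i$.
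\item[(b)] We have $dz_r=\sqrt q\,\Delta z_r\,dr+d\mathcal M_r$, where $\Delta$ is the discrete Laplacian. The martingales $\mathcal M(x)$ are orthogonal, and $d\langle\mathcal M(x)\rangle_r\le Cb^2z_r(x)^2dr$ \cite{BG}.
\item[(c)] The process $X\mapsto z_t(\lfloor LX\rfloor)$ converges in law to $\cZ(T,\cdot)$, locally uniformly \cite{ACQ}. The limit is continuous and strictly positive \cite{MF}.
\item[(d)] For every $k\geq1$ and $r\in[t/2,t]$, the $L^k(\P)$ norms satisfy $\|z_r(x)\|_k\le C_k$ and $\|z_r(x)-z_r(y)\|_k\le C_k(|x-y|/L)^{1/4}$ \cite{DT,CST}.
\end{enumerate}
\end{proposition}

The second sentence of (a) is the shift-invariance of \cite[Theorem 1.2]{BGW}, passed to ASEP through the limit of \cite{Ag}, as in \cite{Zh}.

By (b), $\E z_t$ is the heat flow of $z_0(x)=b^{-1}q^{|x-1|/2}$, so $\E z_t(x)\le Ce^{-|x|/L}$. Interpolating this with (d), and applying Kolmogorov's criterion, we get
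\begin{equation}\label{eq:sup}
\E\max_{jL\le x\le(j+1)L}z_t(x)^4\le Ce^{-c|j|},\qquad j\in\Z .
\end{equation}

\begin{lemma}\label{lem:local}
Fix $K$. Then
$$
\lim_{\ell\to\infty}\limsup_{N\to\infty}\ \sup_{|x|\le KL}\ \sup_{\theta\in[-1,1]^\ell}\E\Bigl|\frac1\ell\sum_{j=1}^\ell\theta_j\bigl(\eta(x+j)-\tfrac12\bigr)\Bigr|=0 .
$$
Moreover, $\P(|w_t^{-1}(0)|\le KL)\to0$ and $\E\,z_t(w_t^{-1}(0))^2\to0$.
\end{lemma}

\begin{proof}
Let $p_r$ be the heat kernel of $\sqrt q\Delta$, and let $\nabla$ be the forward difference. Expand $\sum_j\theta_j\nabla z_t(x+j)$ by Duhamel's formula from time $t/2$. By (d), the term containing $z_{t/2}$ has $L^2$ norm at most $C\ell\|\nabla p_{t/2}\|_{\ell^1}\le C\ell b^2$. By (b) and (d), the stochastic integral has variance at most
$$
Cb^2\int_0^\infty\|\nabla p_r*\theta\|^2dr\le Cb^2\ell .
$$
On the other hand $z_t(y+1)=z_t(y)e^{b(\eta(y)-1/2)}$. For fixed $\ell$ and large $N$ we conclude that
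$$
\Bigl\|z_t(x)\cdot\frac1\ell\sum_j\theta_j\bigl(\eta(x+j)-\tfrac12\bigr)\Bigr\|_2\le C\ell^{-1/2}+Cb\ell .
$$
By (c), $z_t(x)$ is bounded below in probability, uniformly in $|x|\le KL$. The first claim follows.

Translation invariance gives $\P(w_t(x)=0)=\E\eta(x)-\E\eta(x+1)$. In particular $\E\eta(x)$ is monotone in $x$. By the first claim it therefore tends to $\frac12$, uniformly on $|x|\le 2KL$. The second claim follows by telescoping. The third follows from the second and \eqref{eq:sup}.
\end{proof}

Put $D_*=3b^{-1}\log N$, and let $\cB$ be the band of cells with $1\le a\le N$ and $|d|\le D_*$. Define two functions which vanish off $\cB$ and on $\cB$ are given by
$$
\psi=\psi_{w_t},\qquad\bar\psi=\tfrac14m\sqrt b\,z_t .
$$
We also need a coarse version of $\bar\psi$. Given $K,\delta>0$, consider the blocks of cards
$$
J_i=\{a: i\delta\le(N+1-2a)/L<(i+1)\delta\},\qquad -K\le i\delta<K .
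$$
Let $a_i=\max J_i$ and $\zeta_i=z_t(a_i,N+1-a_i)$. Let $v$ equal $\frac14m\sqrt b\,\zeta_i$ on the cells of $\cB$ with $a\in J_i$, and zero elsewhere. By Proposition \ref{prop:known}(a) and (c),
\begin{equation}\label{eq:zeta}
(\zeta_i)_i\xrightarrow[N\to\infty]{d}(\cZ(T,i\delta))_i .
\end{equation}

\begin{proposition}\label{prop:average}
The expectations $\E\|\psi\|^2$ and $\E\|\bar\psi\|^2$ are bounded, and
$$
\limsup_{N\to\infty}\E\|\bar\psi-v\|^2\le C(e^{-cK}+K\sqrt\delta).
$$
If primes denote an independent copy, then $\langle\psi,\psi'\rangle-\langle\bar\psi,\bar\psi'\rangle$ and $\langle\psi,\bar\psi'\rangle-\langle\bar\psi,\bar\psi'\rangle$ tend to zero in probability.
\end{proposition}

\begin{proof}
By \eqref{eq:m}, $bm^2$ is of order $1/(LD_*)$. Each diagonal $x-a=\mathrm{const}$ contains at most $D_*+1$ cells of $\cB$. Hence \eqref{eq:sup} bounds the expected squared norms of $\bar\psi$ and of the restriction of $\psi$ to cells that are not dots. It also shows that the cells with $|x-a|>KL$ contribute at most $Ce^{-cK}$ to these norms. By translation invariance, the dots contribute at most
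$$
C\,\frac{m^2}{b}\,D_*\,\E\,z_t(w_t^{-1}(0))^2\le C\,\E\,z_t(w_t^{-1}(0))^2
$$
to $\E\|\psi\|^2$. This tends to zero, so the dots may be ignored.

To compare $\bar\psi$ with $v$, move from $(a,x)$ to $(a,N+1-a)$, and then along the antidiagonal to $(a_i,N+1-a_i)$. By (a) and (d), the two increments of $z_t$ have second moments $O(\sqrt{D_*/L})=o(1)$ and $O(\sqrt\delta)$. This proves the displayed bound.

For the inner products it suffices to treat $|x-a|\le KL$, with $K$ fixed. Fix $\ell$ and tile this part of $\cB$ by squares $(a_0,a_0+\ell]\times[x_0,x_0+\ell)$. The leftover cells form a vanishing proportion. On each square $z_t$ is constant up to a factor $1+O(b\ell)$. By Lemma \ref{lem:local}, a given square contains no dot with probability $1-o(1)$. In that case $\chi_{w_t}(a,x)=\alpha(x)\beta(a)$ on the square, where
$$
\alpha(x)=\1\{w_t(x)>a_0\},\qquad\beta(a)=\1\{w_t^{-1}(a)<x_0\}.
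$$
By (a), each of $1-\alpha$ and $\beta$ is distributed as a translate of $\eta$. Apply Lemma \ref{lem:local} with $\theta=1$, and then conditionally with $\theta=\alpha'$ or $\theta=\beta'$. The averages of $\alpha$ and $\beta$ over the square are close to $\frac12$. The averages of $\alpha\alpha'$ and $\beta\beta'$ are close to $\frac14$. So the averages of $\chi$ and $\chi\chi'$ are close to $\frac14$ and $\frac1{16}$. The errors are bounded, and tend to zero in probability as $N\to\infty$ and then $\ell\to\infty$, uniformly over the squares. Multiply them by $z_tz_t'$, use the Cauchy--Schwarz inequality and (d), and sum over the squares.
\end{proof}

\section{The biased card shuffle}\label{sec:shuffle}

We now take $P=N^2$ in Section \ref{sec:ff}. Then $c_0,c_1\to1$.

\subsection{Coupling of shuffles on different intervals}

We run shuffles on different intervals with the same Poisson clocks. This coupling preserves the pointwise order of height functions. Discrepancies spread at bounded speed and $t=o(P)$. So with probability $1-o(1)$, the shuffles $w_t^I$ and $w_t$ give the same function $\psi$ on $\cB$. Call this event $\mathcal A$.

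Let $\sigma_t$ be the shuffle on $[1,N]$ started from the identity. The \emph{central heights} are the values $h(a,x)$ with $|a-N/2|\le N/10$ and $|x-N/2|\le N/10$. On $\Omega$ we use $\hat h$ instead of $h$.

\begin{proposition}\label{prop:walls}
We have $d_N(t)\le\|\mu_t-\pi\|_{\TV}+o(1)$. The joint laws of the central heights under $\mu_t$ and under the law of $\sigma_t$ are at total variation distance $o(1)$. The same holds for $\pi$ and $\pi_N$.
\end{proposition}

\begin{proof}
For any of our chains and any fixed $a$, the function $u_r(x)=\E q^{h(a,x)}$ at time $r$ satisfies
\begin{equation}\label{eq:heat}
\partial_ru(x)=u(x-1)+q\,u(x+1)-(1+q)u(x)
\end{equation}
in the interior, and its two boundary values do not change. One checks this on the four occupation patterns of an edge. The equation obeys the maximum principle. For each $\theta$ it has the solution $q^{\theta R}\exp(-r(1-q^\theta)(1-q^{1-\theta}))$. Also, for ordered heights $\hat h\le\hat h'\le\min(a,R)$,
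\begin{equation}\label{eq:markov}
\P(\hat h\ne\hat h')\le\frac{\E q^{\hat h}-\E q^{\hat h'}}{(1-q)\,q^{\min(a,R)}} .
\end{equation}

\emph{Step 1: changing the initial condition.} Let $\sigma_t^\circ$ be the chain on $\Omega$ started from $\sigma^\circ$, coupled with the chain started from $\nu$. Use Lemma \ref{lem:nu} and the solution with $\theta=3/4$. Since $bt\sim2N$, the numerator in \eqref{eq:markov} at time $t$ is at most $q^{3R/4+N/3}$ for large $N$. The ratio is then at most $(1-q)^{-1}q^{N/12+|R-N|/4}$. Its sum over $0\le a\le N$ and all $x$ tends to zero. Hence the law of $\sigma_t^\circ$ is within $o(1)$ of $\mu_t$.

\emph{Step 2: censoring.} Record the relative order of the cards $1,\dots,N$ in $\sigma_t^\circ$. This is an element of $\mathfrak S_N$, and under $\pi$ it has law $\pi_N$. Condition on the trajectories of the low and high cards, which evolve autonomously. The relative order then performs the shuffle on $[1,N]$ from the identity, with some updates censored: the $j$th edge is switched off while the $j$th and $(j+1)$st of these $N$ cards are not neighbors.

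We apply the censoring inequality of Peres and Winkler \cite{PW}, whose proof is short here. The generator is $(1+q)\sum_i(E_i-1)$, where $E_i$ is conditional expectation under $\pi_N$ given everything except the order of the cards in positions $i,i+1$. Each $E_i$ preserves monotonicity in the order of height functions. So the density stays decreasing when we start from the identity. The fibers of $E_i$ are totally ordered, so applying $E_i$ to a decreasing density makes the law stochastically larger. Later updates preserve this comparison. Hence a censored chain gives at least as much mass as $\sigma_t$ to every decreasing set. Take the set on which the density of $\sigma_t$ exceeds $1$, and average over the censoring. This shows that $d_N(t)$ is at most the distance from the law of $\sigma_t^\circ$ to $\pi$. With Step 1, the first claim follows.

\emph{Step 3: the central heights.} For $1\le x\le N+1$ we have $\hat h_{\sigma_r^\circ}\le h_{\sigma_r}$ at all times $r$, because this holds initially and at both endpoints. Put $y_r(x)=q^{(R+a-N)/2}e^{-\gamma r}$, which solves \eqref{eq:heat}. The maximum principle gives
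$$
\E q^{\hat h_{\sigma_r^\circ}(a,x)}\le q^R+q^a+y_r(x).
$$
So the numerator in \eqref{eq:markov} is at most $q^N+y_r(1)$ at $x=1$, and at most $q^a+y_r(N+1)$ at $x=N+1$. It vanishes initially. Dividing a solution of \eqref{eq:heat} by $y$ gives a solution of $\partial_r=\sqrt q\Delta$. Consequently, at time $t$ the numerator is at most
$$
q^N+q^{a+R}+y_t(x)\,\P_x\bigl(\text{the walk with generator $\sqrt q\Delta$ hits $\{1,N+1\}$ by time }t\bigr).
$$
For central cells the hitting probability is at most $Ce^{-cN^2/t}$, and $y_t(x)\le Cq^{\min(a,R)}$ by \eqref{eq:m}. Thus \eqref{eq:markov} is $O(e^{-cN^{2/3}})$. A union bound and Step 1 prove the second claim. Letting time tend to infinity at fixed $N$ removes the last term and proves the third.
\end{proof}

\subsection{The Mallows measure and its height functions}

We describe $\pi$ by inserting the cards in increasing order, as in \cite{GO}. Just before card $a$ is inserted, let $x_0>x_1>\dots$ be the free positions. Let $\lambda_j$ be the number of occupied positions to the left of $x_j$. Then $\lambda=(\lambda_j)_{j\ge0}$ is a partition, and the cell $(a,x_j)$ has $d=\lambda_j-j$. Card $a$ goes to $x_{c_a}$, where the $c_a$ are independent truncated geometric variables.

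All truncations occur beyond $P$. So, at a cost $o(1)$ in total variation, we may use the following model. The $c_a$, $a\ge1$, are i.i.d.\ with $\P(c_a=j)=(1-q)q^j$. The partition is a stationary Markov chain with law proportional to $q^{|\lambda|}$. A step with $c_a=c$ replaces $\lambda_j$ by $\lambda_j+1$ for $j<c$, and by $\lambda_{j+1}$ for $j\ge c$.

The function $\psi_\sigma(a,\cdot)$ vanishes at occupied positions. At free positions,
\begin{equation}\label{eq:psic}
\psi_\sigma(a,x_j)=\sqrt{q(1-q)}\;q^{-(\lambda_j+j)/2-1}\Bigl(\1\{c_a>j\}-\frac q{1-q}\1\{c_a=j\}\Bigr).
\end{equation}
Given the past, these variables are centered and orthogonal, with variances $q^{-\lambda_j}$. Write $(q)_n=\prod_{i=1}^n(1-q^i)$. Then $\P(\lambda_j=n)=q^{n(j+1)}(q)_\infty/((q)_j(q)_n)$. The Durfee rectangle identity therefore gives, for each $d\in\Z$,
\begin{equation}\label{eq:durfee}
\sum_j\E\bigl[q^{-\lambda_j};\,\lambda_j-j=d\bigr]=(q)_\infty\sum_{j\ge\max(0,-d)}\frac{q^{j(j+d)}}{(q)_j(q)_{j+d}}=1 .
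\end{equation}

\begin{lemma}\label{lem:band}
Let $J\subset[1,N]$ be an interval and $D>0$. The probability that $\psi_\sigma(a,x)\ne0$ for some cell with $a\in J$ and $|d|>D$ is at most $C(|J|+b^{-1})q^D$.
\end{lemma}

\begin{proof}
Since $\lambda_j+j\ge|\lambda_j-j|$, formula \eqref{eq:durfee} shows that a cell is a dot with probability at most $(1-q)q^{|d|}$. Suppose that $\psi_\sigma(a,x)\ne0$. If $d<-D$, then the dot of card $a$ also has $d<-D$. If $d>D$, then position $x$ is taken by a card $a'\ge a$, whose dot has offset $d+a'-a$. Summing the probabilities of these dots gives the bound.
\end{proof}

Set
$$
D_\pm=b^{-1}\bigl(2\log(1/b)\pm\sqrt{\log N}\bigr),
$$
rounded to integers. Let $J_i^-$ be the block $J_i$ with its $2D_-+1$ smallest elements removed, and define
$$
X_i=\tfrac14m\sqrt b\sum_{a\in J_i^-}\xi_a,\qquad\xi_a=\sum_{x:\,|d|\le D_-}\psi_\sigma(a,x).
$$

\begin{proposition}\label{prop:clt}
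For fixed $K$ and $\delta$, the vector $(X_i)_i$ converges in law under $\pi$ to independent centered Gaussian variables of variance $\kappa^2\delta$.
\end{proposition}

\begin{proof}
Write $D=D_-$ and $n=|J_i^-|\sim\delta L/2$. The $\xi_a$ are martingale differences with conditional variances
$$
V_a=\sum_jq^{-\lambda_j}\1\{|\lambda_j-j|\le D\}.
$$
By \eqref{eq:durfee}, $\E V_a=2D+1$. By \eqref{eq:m} and $bD\sim\frac23\log N$, we have $\frac1{16}m^2b\,n(2D+1)\to\kappa^2\delta$. By the martingale central limit theorem \cite[Corollary 3.1]{HH}, applied to linear combinations of the $X_i$, it suffices to check the conditional Lindeberg condition and a law of large numbers for the $V_a$.

Let $k$ be the side of the Durfee square of $\lambda$. We have $|\lambda|\ge k^2$ and $\E q^{-|\lambda|/2}=\prod_{i\geq1}(1+q^{i/2})\le e^{2/b}$. Hence $\P(k\ge r)\le e^{2/b-br^2/2}$, and with probability $1-o(1)$ we have $k\le3/b$ at every step. Note that $\lambda_j+j\le|\lambda_j-j|+2k$. So when $k\le 3/b$, formula \eqref{eq:psic} gives, for every value of $c_a$,
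$$
|\xi_a|\le Cb^{-1/2}q^{-D/2}\le Cb^{-3/2}e^{-\sqrt{\log N}/2}=o(\sqrt{nD}).
$$
This is the Lindeberg condition.

Next we bound $\E V_a^2$. Since $V_a\le(2D+1)q^{-D-k}$, all moments of $V_a$ are polynomially bounded in $N$, and the event $k>3/b$ contributes negligibly. Off this event only the indices $j\le D+3/b$ occur in $V_a$. The differences $\lambda_{i-1}-\lambda_i$ are independent geometric variables with ratios $q^i$. Thus
$$
\E q^{-\lambda_1}=\frac1{1-q},\qquad\E q^{-2\lambda_j}=\frac1{(1-q^j)(1-q^{j-1})}\quad(j\ge2).
$$
Also $\P(\lambda_0=r)\le q^r$. The terms $j=0,1$ of $V_a$ therefore have second moments at most $Cq^{-D}/b$. The $L^2$ norms of the other terms sum to at most $CD$. Hence
$$
\E V_a^2\le C(D^2+q^{-D}/b)\le Cb^{-3}e^{-\sqrt{\log N}} .
$$

Finally, run two independent stationary partitions with the same variables $c_a$. If they agree at all indices $\ge j$, they continue to do so, and this threshold drops by one whenever $c_a<j$. Initially we may take $j\le b^{-1}(\log N)^{3/2}$, except with probability smaller than any power of $N$. The time for the threshold to reach zero is a sum of independent geometric variables with means $1/(1-q^i)$, $i\le j$. By a Chernoff bound it is at most $n_0=b^{-1}\log^2N$, again except with probability smaller than any power of $N$. So covariances of the $V_a$ at distance more than $n_0$ are negligible, and
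$$
\operatorname{Var}\sum_{a\in J_i^-}V_a\le Cnn_0\,\E V_a^2+o(1)=o(b^{-6})=o(n^2D^2).
$$
This is the law of large numbers.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $f=d\mu_t/d\pi$. We claim that for every $\eps>0$ there are functions $g_N$ of the central heights such that
\begin{equation}\label{eq:goal}
\limsup_{N\to\infty}\pi(|f-g_N|>\eps)\le\eps,\qquad g_N\xrightarrow{d}g\ \text{ under }\pi,\qquad\E|g-\cL|\le\eps
\end{equation}
for some function $g$ of $B$.

Fix a continuous function $\varphi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For constants $\Lambda,\Lambda'$ set
$$
F_0=\varphi\Bigl(\Lambda^{-2}\delta\sum_i\zeta_i^2\Bigr),\qquad F=F_0\,\1\{\|\psi\|\le\Lambda'\}\,\1_{\mathcal A}.
$$
On the event $F_0>0$ we have $\|v\|\le C\Lambda$. We choose $\Lambda$ large, then $\Lambda'$ large, then $K$ large, then $\delta$ small, and finally let $N\to\infty$. In this order of limits, each of the five replacements below changes the function by an amount that is small in $\pi$-probability. Expectations are over the shuffles $w^I_t$ and $w_t$, with $\sigma$ fixed.

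\emph{(i)} Replace $f$ by $\E[F\,\sK(w_t^I,\sigma)/\pi(\sigma)]$. By \eqref{eq:mu} the difference is nonnegative, with $\pi$-mean $1-\E F$. This is small by \eqref{eq:sup} and Proposition \ref{prop:average}.

\emph{(ii)} Replace the result by $\E[F\,\cE(\psi)]$. By Lemma \ref{lem:band}, $\psi_\sigma$ vanishes off $\cB$ with $\pi$-probability $1-o(1)$. For such $\sigma$, formula \eqref{eq:density} shows that the two functions differ only by the factor $c_0/c_1$.

\emph{(iii)} Replace this by $\E[F\,\cE(v)]$. By Proposition \ref{prop:average}, the three inner products $\langle\psi,\psi'\rangle$, $\langle\psi,v'\rangle$ and $\langle v,v'\rangle$ are close to each other in probability. They are bounded in terms of $\Lambda,\Lambda'$ when $FF'>0$. So the right side of \eqref{eq:fock} is small.

\emph{(iv)} Replace $F$ by $F_0$. The $L^2(\pi)$ error is at most $Ce^{C\Lambda^2}\bigl(\P(\|\psi\|>\Lambda')+\P(\mathcal A^c)\bigr)$.

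\emph{(v)} Replace $\E[F_0\,\cE(v)]$ by
$$
g_N=\E\Bigl[F_0\prod_i(1+\zeta_iX_i)\Bigr].
$$
To justify this, let $v_+$ be the restriction of $v$ to $|d|\le D_+$. Let $v_-$ be its restriction to the cells with $|d|\le D_-$ and $a\in\bigcup_iJ_i^-$. Since $Lq^{D_+}\to0$, Lemma \ref{lem:band} gives $\cE(v)=\cE(v_+)$ on a set of $\pi$-probability $1-o(1)$ which does not depend on $\zeta$. Since $D_+/D_-\to1$ and $D_-=o(L)$, we have $\|v_+-v_-\|\to0$ uniformly on the event $F_0>0$. By \eqref{eq:fock} we may therefore pass to $v_-$.

Two cells in the support of $v_-$ which belong to different blocks and have $a<a'$ satisfy $x>x'$. So any choice of at most one cell per block is a rook placement with $\cro(Y)=0$. These terms of $\cE(v_-)$ add up to exactly $\prod_i(1+\zeta_iX_i)$. By \eqref{eq:bessel}, the remaining terms have squared norm at most $Ce^{C\Lambda^2}\delta^2\sum_i\zeta_i^4$ when $F_0>0$. The expectation of this bound is at most $Ce^{C\Lambda^2}\delta$, by \eqref{eq:sup}.

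\smallskip
The function $g_N$ is a polynomial in the $X_i$, so it depends only on the central heights. Its coefficients are expectations of bounded continuous functions of $\zeta$. Put $\cZ_i=\cZ(T,i\delta)$ and $B_i=B((i+1)\delta)-B(i\delta)$. By \eqref{eq:zeta} and Proposition \ref{prop:clt}, $g_N$ converges in law to
$$
g=\E\Bigl[\varphi\Bigl(\Lambda^{-2}\delta\sum_i\cZ_i^2\Bigr)\prod_i(1+\kappa\cZ_iB_i)\Bigm|B\Bigr].
$$
For a deterministic step function $y$ with values $y_i$,
$$
\E\Bigl(\prod_i(1+y_iB_i)-e^{\int y\,dB-\|y\|^2/2}\Bigr)^2=e^{\|y\|^2}-\prod_i(1+\delta y_i^2)\le e^{\|y\|^2}\delta^2\sum_iy_i^4 .
$$
The exponential is continuous in $y$ as a map from $L^2(\mathbb R)$ to $L^2(\P)$. The step function with values $\cZ_i$ approximates $\cZ(T,\cdot)$ in $L^2(\mathbb R)$, in probability. So $g$ is close in $L^2$ to the expression for $\cL$ in \eqref{eq:L} with the factor $\varphi(\Lambda^{-2}\|\cZ(T,\cdot)\|^2)$ inserted. That expression tends to $\cL$ in $L^1$ as $\Lambda\to\infty$. This proves \eqref{eq:goal}.

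It follows that $f$ converges in law to $\cL$ under $\pi$. Hence
$$
\|\mu_t-\pi\|_{\TV}=\pi\bigl[(1-f)_+\bigr]\longrightarrow\cD_T(s),
$$
and Proposition \ref{prop:walls} gives $\limsup d_N(t)\le\cD_T(s)$.

For the lower bound, note that $f$ and $\cL$ are nonnegative with mean one, so the densities $f$ are uniformly integrable. For the event $A=\{g_N>1\}$,
$$
\mu_t(A)-\pi(A)\ge\|\mu_t-\pi\|_{\TV}-\eps-\pi\bigl[\,|f-1|\,;\,|f-g_N|>\eps\bigr].
$$
The upper limit of the last term tends to zero with $\eps$. The event $A$ depends only on the central heights. By Proposition \ref{prop:walls}, the left side is therefore at most $d_N(t)+o(1)$. Letting $\eps\to0$ completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:limits}}

Shifting white noise by a deterministic function $y$ changes its law by $\operatorname{erf}(\|y\|/\sqrt8)\le\min(1,\|y\|)$ in total variation, where $\|y\|$ is the norm in $L^2(\mathbb R)$. Let $\mathsf p_T=\E\cZ(T,\cdot)$ be the Gaussian density of variance $T$, so that $\|\mathsf p_T\|^2=(4\pi T)^{-1/2}$. The chaos expansion of $\cZ$ gives
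$$
\E\|\cZ(T,\cdot)-\mathsf p_T\|^2=O(\sqrt T)\,\|\mathsf p_T\|^2\qquad\text{as }T\to0.
$$
The first limit follows by convexity of the total variation distance.

For the second, put $A_T=e^{T/24}\int\cZ(T,X)\,dX$. The integral has the law of the solution with flat initial data at one point. The convergence of the KPZ equation to the KPZ fixed point \cite{QS,Vi,Wu} therefore gives
\begin{equation}\label{eq:flat}
2T^{-1/3}\log A_T\xrightarrow[T\to\infty]{d}F_1 .
\end{equation}
Let $s=\frac12T^{1/3}u$. Consider the event that the increment of the process over $[-T^2,T^2]$ exceeds $T^2$. For $B$ its probability tends to zero. The shift adds $e^{-s}A_T$ to this increment, up to an error whose mean tends to zero. By \eqref{eq:flat}, $\liminf\cD_T(s)\ge1-F_1(u)$.

Conversely, $\cD_T(s)\le\E\min(1,\kappa\|\cZ(T,\cdot)\|)$. By linearity of the equation and Minkowski's inequality,
$$
\E\bigl[\kappa\|\cZ(T,\cdot)\|\bigm|\cZ(T-1,\cdot)\bigr]\le Ce^{-s}A_{T-1}.
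$$
So $\cD_T(s)\le\E\min(1,Ce^{-s}A_{T-1})$, which tends to $1-F_1(u)$ by \eqref{eq:flat}. \qed

\begin{remark}
By a diagonal argument, Theorems \ref{thm:main} and \ref{thm:limits} give the GOE profile when $N(1-q)^3$ tends to infinity slowly enough, and the Gaussian profile when it tends to zero slowly enough. We do not prove these statements for arbitrary rates. Theorem \ref{thm:density} holds for every $q$, but Section \ref{sec:asep} uses the critical scaling, both in the convergence to $\cZ$ and in the estimate of the dots.
\end{remark}

\end{document}
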